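\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ok}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Ql}{\overline{\Q}_\ell}

\begin{document}
\title[Towers of curves on Shimura varieties]{Towers of curves on Shimura varieties over finite fields of odd degree}
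\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of $\F_{p^n}$-points of a curve at which a non-isoclinic $F$-isocrystal has scalar Frobenius. For bounded rank, the bound is a constant times $p^{\lfloor n/2\rfloor}$ times the Euler characteristic. When $n$ is odd, this improves the Drinfeld--Vl\u adu\c t bound by a factor of order $\sqrt p$ for the congruence tower over any curve in the special fiber of a given Shimura variety of Hodge type, whatever the level at $p$. Over $\F_p$ the bound is independent of $p$.

We also show that the exponent is attained for every odd $n\geq 3$, by a Kottwitz--Rapoport stratum at Iwahori level.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
One of the first applications of the mod-$p$ points of Shimura varieties was the construction of curves with many rational points. Let $q=p^n$ and $m=\lfloor n/2\rfloor$. Ihara's constant $A(q)$ is the limit superior of $\#C(\F_q)/g(C)$, as $C$ runs over the curves over $\F_q$ and the genus tends to infinity. Drinfeld and Vl\u adu\c t \cite{DV} proved that
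$$A(q)\leq \sqrt q-1.$$
For even $n$ this is an equality, as is shown by towers of modular curves and Shimura curves \cite{Ih}, \cite{TVZ}. For odd $n$ even the order of magnitude of $A(q)$ as $p\to\infty$ is unknown. Zink \cite{Zi} used the bad reduction of Shimura surfaces to show $A(p^3)\geq 2(p^2-1)/(p+2)$. Bassa, Beelen, Garcia and Stichtenoth \cite{BBGS} extended this to a lower bound of size about $2p^m$ for all odd $n\geq 3$. For $n=1$ there is Serre's bound $A(p)\geq c\log p$, which comes from class field towers \cite{Se}.

The Langlands--Rapoport conjecture \cite{LR} explains where the points of the modular examples come from. An isogeny class over $\F_q$ contributes in proportion to the volume, as the level away from $p$ shrinks, only if its Frobenius is central. The isogeny classes were described by Kisin \cite{Ki} at hyperspecial level. At parahoric level this was done by Zhou \cite{Zh} for residually split groups, and for general groups in \cite{vH}, \cite{GLX}. At such levels, classes with central Frobenius occur over fields of odd degree, and even over $\F_p$; an example is an abelian surface with Frobenius $\sqrt p$. One may therefore hope to approach the Drinfeld--Vl\u adu\c t bound for odd $n$ by passing a curve of small genus through many of these points, and pulling back the congruence tower. We show that this is impossible for groups of bounded size.

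To state the result, let $\ell\neq p$ be a prime, $\overline C$ a smooth projective connected curve over $\overline{\F}_p$, and $A$ an abelian variety over its function field. Let $\Gamma\subset GL(T_\ell A)$ be the image of the Galois group, and assume that $\Gamma$ is infinite. Adjoining the $\ell^i$-torsion of $A$ gives a tower of curves $\overline C_i\to\overline C$. By a \emph{model} of this tower over $\F_q$ we mean any tower $(C_i)_{i\geq0}$ of curves over $\F_q$ whose base change is $(\overline C_i)$. We do not ask that $A$ descend to $\F_q$. Let $r(A)\geq 2$ be the least dimension of an irreducible constituent of $T_\ell A\otimes\Ql$ on which $\Gamma$ has infinite image. For $r\geq 2$ we set
$$b(r,q)=\begin{cases}(r-1)/2&\text{if } n=1,\\ p^m/2&\text{if } n>1,\ r=2,\\ (r-2)(1+r/p)\,p^m&\text{if } n>1,\ r\geq 3.\end{cases}$$

\begin{thm}\label{tower}
For every model $(C_i)$ over $\F_q$ we have
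$$\lim_{i\to\infty}\frac{\#C_i(\F_q)}{g(C_i)}\leq 2\,b(r(A),q).$$
In particular, over $\F_p$ the limit is at most $r(A)-1$.
\end{thm}

For odd $n$ this is stronger than the Drinfeld--Vl\u adu\c t bound as soon as $p\geq 4r(A)^2$. The integer $r(A)$ can be much smaller than $\dim A$. For instance it equals $2$ for curves in Hilbert modular varieties of any dimension. For a curve in the special fiber of a Shimura variety of Hodge type, it is bounded in terms of the Shimura datum (Corollary \ref{shimura}).

The proof of Drinfeld and Vl\u adu\c t uses the archimedean absolute values of Frobenius eigenvalues, and these do not see the parity of $n$. Our proof is $p$-adic, and rests on the following statement, in which no abelian variety appears.

\begin{thm}\label{main}
Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\F_q$, let $D\subset C$ be a reduced divisor, and put $\chi=\max(0,2g-2+\deg D)$. Let $\cE$ be an $F$-isocrystal of rank $r$ on $C$ with logarithmic poles along $D$, and with coefficients in a finite extension of $\Q_p$. Assume that $\cE$ is not isoclinic at the generic point. Then the number of points of $(C-D)(\F_q)$ at which the Frobenius of $\cE$ is a scalar is at most $b(r,q)\,\chi$.
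\end{thm}

There is no condition on the slopes of $\cE$ or on the ramification of its coefficient field. This is why the result applies at primes of bad reduction. The proof has two steps.

1) After a twist, the least generic slope is $0$. We define a height for the Frobenius-stable lattices in $\cE$, and show that a lattice of minimal height reduces to a vector bundle whose Harder--Narasimhan slopes are $O_r(\chi)$.

2) At a point where $\varphi^n$ is a scalar $\alpha$, we have $\varphi^{-(m+1)}=\alpha^{-1}\varphi^{n-m-1}$. Since $m+1>n/2$, this forces $\varphi^{-(m+1)}$ to have a smaller denominator there than at the generic point, provided we choose correctly between $\cE$ and its dual. So the leading term of $\varphi^{-(m+1)}$ vanishes at the point, and being horizontal, it vanishes to order at least $p$. By 1) it has $O_r(p^{m+1}\chi)$ zeros.

Step 1) is a variant of Langton's method of elementary modifications \cite{Lt}. That method was applied to crystals by Esnault and Shiho \cite{ES}, and related boundedness arguments appear in \cite{Ke3} and \cite{BST}. The estimate of Lemma \ref{bundles} goes back to \cite{SB} and \cite{Su}. That a scalar Frobenius over $\F_p$ is incompatible with a non-trivial Hodge polygon is an old observation, see \cite{Ar}, \cite{CE}. Step 2) turns it into a count, and extends it to all $n$.

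For even $n$ the exponent $m$ is attained by Shimura curves. For odd $n$ it is attained at Iwahori level.

\begin{thm}\label{sharp}
Let $p>2$ and $n=2m+1\geq 3$. There is a curve in the special fiber of a unitary Shimura variety with Iwahori level structure such that $r(A)\leq n$, and such that its tower has a model over $\F_q$ with
$$\lim_{i\to\infty}\frac{\#C_i(\F_q)}{g(C_i)}\geq 2\Big(\frac1{p^m-1}+\frac1{p^{m+1}-1}\Big)^{-1}.$$
\end{thm}

The number on the right is that of \cite{Zi} and \cite{BBGS}, and we claim no new lower bound for $A(q)$. The example shows that the exponent in Theorem \ref{tower} is sharp. For $r=n=3$ the leading constant is sharp too: the upper bound is $2p+6$, and the lower bound exceeds $2p-4$.

These results fall short of a new upper bound for $A(q)$ itself. The constant grows with $r$, so we do not exclude towers with limit at least $\varepsilon\sqrt q$ for odd $n$; we show that they require $r\geq\varepsilon\sqrt p/4$. Class field towers and towers of Drinfeld modular type are not covered. For an arbitrary $\ell$-adic local system, our argument would need the semisimplicity of Frobenius (Remark \ref{ss}).

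The paper is organized as follows. Section 2 collects facts about connections and crystals on curves. Section 3 carries out step 1), and section 4 carries out step 2) and proves Theorem \ref{main}. In section 5 we use crystalline companions to deduce Theorem \ref{tower}. Section 6 contains the application to Shimura varieties and the proof of Theorem \ref{sharp}.

\section{Preliminaries}

\subsection{}Let $k=\F_q$, and let $\sigma$ be the Frobenius of $W=W(k)$. Let $C$, $D$ and $\chi$ be as in Theorem \ref{main}, and put $U=C-D$. Let $K$ be a finite extension of $\Q_p$, with ring of integers $\Ok$, uniformizer $\varpi$, residue field $\kappa$, and valuation $v$ normalized by $v(p)=1$. We are free to enlarge $K$, and we assume that $k$ embeds in $\kappa$.

The curve $Y=C\otimes_{\F_p}\kappa$ is a disjoint union of geometrically connected curves $Y_j$ over $\kappa$, for $j\in\Z/n\Z$. Each point of $C(k)$ has exactly one point above it on each $Y_j$, and that point is $\kappa$-rational. The absolute Frobenius of $C$ induces a $\kappa$-morphism $F:Y\to Y$. We number the components so that $F$ restricts to a map $Y_j\to Y_{j+1}$. This is the relative Frobenius of $Y_j$, and it is finite flat of degree $p$.

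\subsection{}By a connection on $Y_j$ we mean one with values in $\Omega=\Omega^1_{Y_j}(\log D)$. This line bundle has degree at most $\chi$. Subbundles are saturated by definition, and a subsheaf is \emph{horizontal} if the connection preserves it. The saturation of a horizontal subsheaf is horizontal.

We write $\mu$ for the slope of a bundle, and $\mu_{\max}$ for its largest Harder--Narasimhan slope. A bundle with connection is \emph{$\nabla$-semistable} if no horizontal subbundle has larger slope. As usual, every bundle with connection has a filtration by horizontal subbundles whose graded pieces are $\nabla$-semistable of decreasing slopes. A pullback $F^*\cB$ is always given its canonical connection.

\begin{lemma}\label{bundles}
Let $\cB$ be a vector bundle of rank $t$ on a component of $Y$.

i) If $\cB$ carries a connection for which it is $\nabla$-semistable, then its Harder--Narasimhan slopes differ from $\mu(\cB)$ by at most $(t-1)\chi/2$.

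ii) Every horizontal subbundle of $F^*\cB$ is the pullback of a subbundle of $\cB$.

iii) We have $\mu_{\max}(F^*\cB)\leq p\,\mu_{\max}(\cB)+(t-1)\chi/2$. If $t=2$ and $\deg\cB=0$, then $\mu_{\max}(F^*\cB)\leq\max(p\,\mu_{\max}(\cB),\chi/2)$.
\end{lemma}

\begin{proof}
i) A non-zero proper step $\cB'$ of the Harder--Narasimhan filtration has slope larger than $\mu(\cB)$, so it is not horizontal. Hence the linear map $\cB'\to(\cB/\cB')\otimes\Omega$ induced by the connection is non-zero. It follows that consecutive Harder--Narasimhan slopes differ by at most $\chi$. List the slopes with multiplicity as $\lambda_1\geq\dots\geq\lambda_t$. Then $\lambda_1-\lambda_i\leq(i-1)\chi$ and $\lambda_i-\lambda_t\leq(t-i)\chi$, and we average over $i$.

ii) By Cartier descent over the function field, the given subbundle agrees generically with the pullback of a subbundle of $\cB$. Both are saturated, so they are equal.

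iii) By ii), the pullback of a semistable bundle is $\nabla$-semistable. Apply i) to the pullbacks of the graded pieces of the Harder--Narasimhan filtration of $\cB$. For the last assertion, note that either $\cB$ is semistable of slope $0$, or these pieces are line bundles.
\end{proof}

\begin{lemma}\label{order}
Let $\theta$ be a non-zero horizontal map between bundles with connection on $Y_j$. Its order of vanishing at a $\kappa$-point $y$ above $U$ is divisible by $p$.
\end{lemma}

\begin{proof}
Write $\theta=z^e\theta_0$, where $z$ is a local parameter at $y$ and $\theta_0(y)\neq0$. Then $e\,\theta_0\,dz+z\nabla\theta_0=0$. The connections have no pole at $y$, so $e\,\theta_0(y)=0$.
\end{proof}

\subsection{}\label{crystals}Fix a smooth formal lift $(\mathfrak C,\mathfrak D)$ of $(C,D)$ over $W$, and put $\fY=\mathfrak C\otimes_{\Z_p}\Ok$. This is a regular formal scheme of dimension $2$ with special fiber $Y$. By a \emph{crystal} we mean a vector bundle $\cM$ on $\fY$ with a topologically quasi-nilpotent connection having logarithmic poles along $\mathfrak D$. By \cite[Theorem 6.2]{Ka}, this is the same as a locally free logarithmic crystal on $(C,D)$ with an action of $\Ok$.

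There is an exact functor $F^*$ on coherent modules with such a connection. Locally it is the pullback by a lift of Frobenius to $\mathfrak C$, extended $\Ok$-linearly. The differential of such a lift is divisible by $p$. So on modules killed by $\varpi$, the functor $F^*$ is the pullback by $F:Y\to Y$ with its canonical connection.

\begin{definition}
An \emph{$F$-isocrystal of rank $r$} is a module with connection $\cE=\cM[1/p]$, where $\cM$ is a crystal of rank $r$, together with a horizontal isomorphism $\varphi:F^*\cE\to\cE$. A \emph{lattice} in $\cE$ is a locally free coherent horizontal submodule $\cM'$ with $\cM'[1/p]=\cE$. It is \emph{effective} if $\varphi(F^*\cM')\subset\cM'$.
\end{definition}

Every lattice is a crystal, since topological quasi-nilpotence does not depend on the lattice. We write $\varphi^a:F^{a*}\cE\to\cE$ for the iterates of $\varphi$, and abbreviate the lattice $\varphi^a(F^{a*}\cM)$ to $\varphi^a\cM$.

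Since $\cM/\varpi\cM$ is torsion-free on $Y$, a section of $\cE$ lies in $\cM$ if it does so at the generic points of $Y$. Conversely, let $\cN\subset\cE$ be a coherent horizontal submodule with $\cN[1/p]=\cE$. The sections which lie in $\cN$ at the generic points form the reflexive hull of $\cN$. This is a lattice, because $\fY$ is regular of dimension $2$.

For $x\in U(k)$, the fiber $\cM_x$ of a lattice is a module over $W\otimes_{\Z_p}\Ok$. Its reduction modulo $\varpi$ is the sum of the fibers of $\cM/\varpi\cM$ at the $n$ points above $x$. The map $\varphi$ induces a $\sigma\otimes1$-linear bijection $\varphi_x$ of $\cE_x=\cM_x[1/p]$. We say that the Frobenius at $x$ is a \emph{scalar} if $\varphi_x^n\in K^\times$.

\subsection{}The slopes of $\cE$ at a point are those of the isocrystal obtained by forgetting the action of $K$. Let $s_-$ and $s_+$ be the least and the greatest slope at the generic point. The mean slope $\overline s$ is the same at all points of $U$, because the determinant of $\varphi$ is a power of $p$ times a unit. Thus if $\varphi_x^n=\alpha\in K^\times$, then $v(\alpha)=n\overline s$. Multiplying $\varphi$ by $c\in K^\times$ adds $v(c)$ to all the slopes, and passing to the dual changes their signs. Neither operation changes the set of points with scalar Frobenius.

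\begin{lemma}\label{slopes}
i) If $s_-\geq0$, then $\cE$ contains an effective lattice.

ii) If $\cM$ is a lattice and $\varpi^e\cM\subset\varphi^a\cM$, then $v(\varpi^e)\geq as_+$.
\end{lemma}

\begin{proof}
Inclusions of lattices can be checked at the generic point of $C$, and hence over the Witt vectors of an algebraic closure of its residue field. There ii) follows from the Dieudonn\'e--Manin classification.

For i) we follow \cite[\S2.6]{Kz}. Let $\cM$ be any lattice. By the same classification, there is an $e$ with $\varphi^a\cM\subset\varpi^{-e}\cM$ for all $a\geq0$. So $\sum_a\varphi^a\cM$ is coherent, and its reflexive hull is an effective lattice.
\end{proof}

\section{Lattices of minimal height}
In this section we find lattices whose reductions are close to being semistable. We fix an $F$-isocrystal $\cE$ of rank $r\geq2$. For a lattice $\cM$ we write $\cV=\cM/\varpi\cM$, and $\cV_j$ for its restriction to $Y_j$.

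\subsection{}The degree of a coherent sheaf on $Y$ is the sum of its degrees on the components. By d\'evissage, the degree extends to an additive function on coherent $\Ok_{\fY}$-modules killed by a power of $\varpi$.

\begin{lemma}\label{zero}
For every lattice $\cM$ and every $j$ we have $\deg\cV_j=0$.
\end{lemma}

\begin{proof}
On a component of $\fY$, the determinants of two lattices differ by a power of $\varpi$, so they are isomorphic. Applying this to $\cM$ and $\varphi\cM$ gives $\deg\cV_j=p\deg\cV_{j+1}$. Hence $\deg\cV_j=q\deg\cV_j$.
\end{proof}

For two lattices we define
$$[\cM:\cM']=\deg(\cM/\varpi^e\cM'),\qquad e\gg0.$$
By Lemma \ref{zero}, this integer does not depend on $e$. It satisfies
\begin{equation}\label{index}
[\cM:\cM'']=[\cM:\cM']+[\cM':\cM''],\qquad[\varphi\cM:\varphi\cM']=p\,[\cM:\cM'].
\end{equation}
For the second identity, filter $\cM/\varpi^e\cM'$ by the powers of $\varpi$, and use that $F^*$ is exact and multiplies degrees on $Y$ by $p$.

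\begin{definition}
The \emph{height} of a lattice $\cM$ is $h(\cM)=[\cM:\varphi\cM]$.
\end{definition}

For the Dieudonn\'e crystal of an abelian scheme, this is a positive multiple of the degree of the Hodge bundle.

\begin{lemma}\label{positive}
Every lattice has height $h(\cM)\geq0$.
\end{lemma}

\begin{proof}
Choose $e\geq0$ with $\varpi^e\cM\subset\varphi\cM\subset\varpi^{-e}\cM$. Then for all $a\geq 1$,
$$\varpi^{2ae}\cM\subset\varpi^{ae}\varphi^a\cM\subset\cM.$$
Hence $\cM/\varpi^{ae}\varphi^a\cM$ has a filtration with $2ae$ steps, whose graded pieces are quotients of $\cV$. The degrees of the quotients of $\cV$ are bounded below, say by $-c$. By \eqref{index},
$$(1+p+\dots+p^{a-1})\,h(\cM)=[\cM:\varphi^a\cM]\geq-2aec.$$
Now let $a$ tend to infinity.
\end{proof}

If $\cM$ is effective, then $\varphi$ reduces to a horizontal map $\overline\varphi:F^*\cV\to\cV$.

\begin{lemma}\label{modify}
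Let $\cW\subset\cV_j$ be a horizontal subbundle, extended by zero on the other components. Then its preimage $\cM'\subset\cM$ is a lattice, and
$$h(\cM')=h(\cM)-(p-1)\deg\cW.$$
If $\cM$ is effective and $\overline\varphi(F^*\cW)=0$, then $\cM'$ is effective.
\end{lemma}

\begin{proof}
The module $\cM'$ is horizontal. It is locally free because $\cM/\cM'=\cV/\cW$ is locally free on $Y$. By Lemma \ref{zero} we have $[\cM:\cM']=-\deg\cW$, and by \eqref{index}
$$h(\cM')=[\cM':\cM]+h(\cM)+[\varphi\cM:\varphi\cM']=h(\cM)+(p-1)[\cM:\cM'].$$
Under the last hypothesis we have $\varphi\cM'\subset\varpi\cM\subset\cM'$.
\end{proof}

\subsection{}For a lattice $\cM$, let $\nu(\cM)$ be the largest slope of a non-zero horizontal subbundle of one of the $\cV_j$. Let $\beta(\cM)=\max_j\mu_{\max}(\cV_j)$. Both numbers are non-negative by Lemma \ref{zero}.

\begin{prop}\label{lattice}
i) There is a lattice $\cM$ with $\nu(\cM)=0$ and $\beta(\cM)\leq(r-1)\chi/2$.

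ii) Suppose $s_-\geq0$. If $r=2$, the lattice in i) can be taken to be effective. If $r\geq3$, there is an effective lattice $\cM$ with
$$\nu(\cM)\leq\frac{p\,(r-2)\chi}{2(p-1)},\qquad\beta(\cM)\leq(r-2)\chi\Big(1+\frac1{2(p-1)}\Big).$$
\end{prop}

\begin{proof}
i) By Lemma \ref{positive} there is a lattice of minimal height. By Lemma \ref{modify} it has $\nu=0$, so each $\cV_j$ is $\nabla$-semistable. Now apply Lemma \ref{bundles} i).

ii) By Lemmas \ref{slopes} and \ref{positive}, there is a lattice $\cM$ which has minimal height among the effective lattices. Write $\nu=\nu(\cM)$, and suppose $\nu>0$. Choose a horizontal subbundle $\cW\subset\cV_j$ of slope $\nu$. It is $\nabla$-semistable, and its rank is at most $r-1$ since $\deg\cV_j=0$.

By Lemma \ref{modify} and minimality, the map $\overline\varphi:F^*\cW\to\cV_{j-1}$ is non-zero. Its kernel is a horizontal subbundle, so it equals $F^*\cW'$ for a proper subbundle $\cW'\subset\cW$. Its image is a horizontal subsheaf of $\cV_{j-1}$ isomorphic to $F^*(\cW/\cW')$. Lemma \ref{bundles} i), applied to $\cW$, now gives
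$$\nu\geq p\,\mu(\cW/\cW')\geq p\Big(\nu-\frac{(r-2)\chi}2\Big).$$
This is the asserted bound for $\nu$. When $r=2$ it shows that $\nu=0$, and we conclude as in i).

Let $r\geq3$. If $\cV_j$ is $\nabla$-semistable, then $\mu_{\max}(\cV_j)\leq(r-1)\chi/2\leq(r-2)\chi$. Otherwise $\cV_j$ has a filtration whose graded pieces are $\nabla$-semistable, of rank at most $r-1$ and slope at most $\nu$. Then $\mu_{\max}(\cV_j)\leq\nu+(r-2)\chi/2$. In both cases we get the bound for $\beta$.
\end{proof}

\section{Points with scalar Frobenius}
We now assume that $\cE$ is not generically isoclinic, so that $r\geq 2$ and $s_-<\overline s<s_+$. Let $\Sigma\subset U(k)$ be the set of points with scalar Frobenius.

\subsection{}The following proposition is the place where the parity of $n$ enters.

\begin{prop}\label{window}
Let $\cM$ be a lattice. If $n>1$, assume that $\cM$ is effective, that $s_-=0$, and that $s_+\geq2\overline s$. Then
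$$\#\Sigma\leq\max_j\mu_{\max}(F^{m*}\cV_j)+\frac{(r-1)\,\nu(\cM)}p.$$
\end{prop}

\begin{proof}
Put $a=m+1$, so that $n/2<a\leq n$. Let $e$ be the least integer with $\varpi^e\cM\subset\varphi^a\cM$. Then $\varpi^e(\varphi^a)^{-1}$ maps $\cM$ to $F^{a*}\cM$, and its reduction
$$\theta:\cV\to F^{a*}\cV$$
is horizontal and non-zero. By Lemma \ref{slopes} ii) we have
\begin{equation}\label{strict}
v(\varpi^e)\geq as_+>n\overline s.
\end{equation}
For $n=1$ the second inequality says $s_+>\overline s$. For $n>1$ it holds because $s_+\geq2\overline s>0$ and $2a>n$.

Let $x\in\Sigma$, with $\varphi_x^n=\alpha$. On $\cE_x$ we have
$$\varpi^e\varphi_x^{-a}=\varpi^e\alpha^{-1}\varphi_x^{n-a}.$$
The map $\varphi_x^{n-a}$ preserves $\cM_x$, since either $n=a=1$ or $\cM$ is effective. As $v(\alpha)=n\overline s$, the factor $\varpi^e\alpha^{-1}$ is divisible by $\varpi$, by \eqref{strict}. Hence $\theta$ vanishes at every point of $Y$ above $x$.

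Choose $j$ such that $\theta$ is non-zero on $Y_j$. Let $\Sigma_j\subset Y_j$ be the reduced divisor above $\Sigma$, which has degree $\#\Sigma$. Put $\cB=(F^{m*}\cV)|_{Y_{j+1}}$, so that on $Y_j$ we have $\theta:\cV_j\to F^*\cB$. Let $\mathcal I$ be the image of this map.

The kernel of $\theta$ is horizontal of rank at most $r-1$, so its degree is at most $(r-1)\nu(\cM)$. Since $\deg\cV_j=0$, we get $\mu(\mathcal I)\geq-(r-1)\nu(\cM)$. By Lemma \ref{order}, $\theta$ vanishes along $p\Sigma_j$. So the saturation of $\mathcal I$ in $F^*\cB$ contains $\mathcal I(p\Sigma_j)$. This saturation is horizontal, and by Lemma \ref{bundles} ii) it is the pullback of a subbundle of $\cB$. Comparing slopes,
$$p\,\#\Sigma-(r-1)\nu(\cM)\leq p\,\mu_{\max}(\cB).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $n=1$, apply Proposition \ref{window} to the lattice of Proposition \ref{lattice} i). This gives $\#\Sigma\leq(r-1)\chi/2$.

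Let $n>1$. Replacing $\cE$ by its dual if necessary, we may assume $s_+-\overline s\geq\overline s-s_-$. After enlarging $K$ and multiplying $\varphi$ by a constant, we may assume $s_-=0$. Then $s_+\geq2\overline s$, and Proposition \ref{window} applies to the lattice $\cM$ of Proposition \ref{lattice} ii).

If $r=2$, then $\nu(\cM)=0$. By Lemma \ref{bundles} iii) and induction, $\mu_{\max}(F^{m*}\cV_j)\leq p^m\chi/2$, as required. If $r\geq3$, the same lemma gives
$$\mu_{\max}(F^{m*}\cV_j)\leq p^m\beta(\cM)+\frac{(r-1)\chi}2\cdot\frac{p^m-1}{p-1}.$$
Inserting the bounds for $\beta(\cM)$ and $\nu(\cM)$, we find
$$\#\Sigma\leq\Big((r-2)p^m+\frac{(2r-3)p^m+(r-1)(r-3)}{2(p-1)}\Big)\chi.$$
The numerator of the fraction is at most $r(r-2)p^m$, and its denominator is at least $p$. So $\#\Sigma\leq(r-2)(1+r/p)p^m\chi$.
\end{proof}

\section{Towers of curves}
In this section we deduce Theorem \ref{tower}. The abelian variety need not be defined over $k$, so we use the theory of companions to obtain an $F$-isocrystal over $k$.

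\subsection{}Let $\cL$ be an irreducible lisse $\Ql$-sheaf on $U$ whose determinant has finite order. We use the following results.

a) (\cite[Th\'eor\`eme VII.6]{La}) The characteristic polynomials of Frobenius on $\cL$ at the closed points of $U$ have coefficients in one number field. Their roots have complex absolute value $1$, and are units at all finite places not above $p$.

b) (\cite[\S4 and Appendix]{Ab}) For each isomorphism $\iota:\Ql\cong\overline\Q_p$ there is an irreducible overconvergent $F$-isocrystal $\cE_\iota$ on $U$ with the same characteristic polynomials, called the companion of $\cL$. These polynomials determine an overconvergent $F$-isocrystal up to semisimplification. Every irreducible lisse sheaf is a constant twist of one with determinant of finite order, so it too has an irreducible companion.

c) (\cite[\S2.4]{Ke2}, \cite[Theorem 6.4.5]{Ke1}) If $\cL$ has unipotent local monodromy along $D$, then so does $\cE_\iota$. In that case $\cE_\iota$ extends, with its Frobenius and its coefficients, to a convergent logarithmic isocrystal on $(C,D)$ with nilpotent residues.

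The extension in c) is an $F$-isocrystal in the sense of \S\ref{crystals}. Indeed, by convergence, the iterated derivatives of any coherent integral model stay bounded. They therefore generate a coherent horizontal submodule with topologically quasi-nilpotent connection, and its reflexive hull is a crystal.

\begin{prop}\label{adic}
Let $\cL$ be a geometrically irreducible lisse $\Ql$-sheaf of rank $r$ on $U$. Assume that it has infinite monodromy, determinant of finite order, and unipotent local monodromy along $D$. Assume also that $\cL|_{U_{\kbar}}$ embeds in $T_\ell A\otimes\Ql$ for an abelian scheme $A$ over $U_{\kbar}$. Then Frobenius acts on $\cL$ by a scalar at no more than $b(r,q)\chi$ points of $U(k)$.
\end{prop}

\begin{proof}
We first show that some $\cE_\iota$ is not generically isoclinic, by the argument of \cite{Ko}. Suppose that all of them are. Their slope is $0$, because the determinant has finite order. By specialization of Newton polygons, they have slope $0$ at every closed point. By a) and Kronecker's theorem, all Frobenius eigenvalues of $\cL$ are then roots of unity of bounded degree. By the Chebotarev density theorem, the trace takes only finitely many values on the monodromy group. An irreducible linear group with this property is finite, by Burnside's theorem. This is a contradiction.

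Fix such an $\iota$. We claim that Frobenius is semisimple on the fibers of $\cE_\iota$. Let $k'/k$ be a finite extension such that $A$ is defined over $U_{k'}$. The space of geometric homomorphisms from $\cL$ to $T_\ell A\otimes\Ql$ is non-zero, so it contains an eigenvector for the Frobenius of $k'$. Hence a constant twist of $\cL|_{U_{k'}}$ is an irreducible subsheaf of $T_\ell A\otimes\Ql$.

Let $\mathbb D$ be the dual of the contravariant Dieudonn\'e isocrystal of $A$, with coefficients extended to $\overline\Q_p$. It is overconvergent \cite[\S4]{KT}, and it has the same characteristic polynomials as $T_\ell A$. By b), its irreducible constituents are the companions of those of $T_\ell A\otimes\Ql$. So a constant twist of $\cE_\iota|_{U_{k'}}$ is a subquotient of $\mathbb D$. The Frobenius endomorphism of an abelian variety over a finite field is semisimple, being central in a semisimple algebra. Thus for $x\in U(k)$, a power of $\varphi_x^n$ is semisimple, and hence so is $\varphi_x^n$.

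If Frobenius at $x$ is a scalar on $\cL$, then $\varphi_x^n$ is semisimple with a single eigenvalue, so it is a scalar too. Now apply Theorem \ref{main}.
\end{proof}

\begin{remark}\label{ss}
The abelian scheme was used only to see that $\varphi_x^n$ is semisimple. This is expected for every irreducible overconvergent $F$-isocrystal, but we do not prove it.
\end{remark}

\subsection{}We return to the notation of Theorem \ref{tower}. By \cite[1.3.9 and 3.4.1]{De}, the group $\Gamma$ acts semisimply on $T_\ell A\otimes\Ql$, and the identity component of its Zariski closure is semisimple. In particular, the determinant of each constituent has finite order. Since $\Gamma$ is infinite, it follows that $r(A)$ is defined and is at least $2$. Let $\Gamma_i\subset\Gamma$ be the open normal subgroup which corresponds to $\overline C_i$.

\begin{proof}[Proof of Theorem \ref{tower}]
We may discard finitely many levels of the tower. This replaces $\Gamma$ by some $\Gamma_i$, which does not increase $r(A)$, and $b(r,q)$ is increasing in $r$. We write $C$ for the bottom curve and $d_i$ for the degree of $C_i$ over $C$.

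By Raynaud's criterion, we may thus assume that $A$ has semistable reduction everywhere. The points of bad reduction are exactly the branch points of the tower, so they form a divisor $D$ defined over $k$. At these points inertia acts unipotently, through a group isomorphic to $\Z_\ell$. So the tower is tame, and the ramification indices above $D$ tend to infinity. By the Riemann--Hurwitz formula,
$$\lim_i\frac{2g(C_i)-2}{d_i}=2g-2+\deg D.$$
This number is positive. Otherwise the tame fundamental group of $U_{\kbar}$ would be abelian, which contradicts $r(A)\geq2$. Hence it equals $\chi$.

The points above $D$ contribute $o(d_i)$ to $\#C_i(k)$. The model gives an action of the Frobenius of $k$ on the group $\Gamma$ of deck transformations; let $\Gamma'$ be the subgroup which it fixes. For $x\in U(k)$, the geometric fiber of $\varprojlim C_i$ over $x$ is a $\Gamma$-torsor. Its set of rational points is either empty or a $\Gamma'$-orbit. The proportion of rational points in the fiber of $C_i$ over $x$ decreases to the Haar measure of this set.

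If $\Gamma'$ is not open, this measure is zero for all $x$, and the limit in the theorem is $0$. If $\Gamma'$ is open, we may discard more levels and assume $\Gamma'=\Gamma$. The tower is then Galois over $k$ with group $\Gamma$. So it defines a homomorphism $\rho:\pi_1(U)\to\Gamma$ which extends the geometric monodromy of $A$. Let $\Sigma$ be the set of $x\in U(k)$ with $\rho(\mathrm{Frob}_x)=1$. Then
$$\lim_i\frac{\#C_i(k)}{g(C_i)}=\frac{2\,\#\Sigma}\chi.$$

Compose $\rho$ with a constituent of dimension $r(A)$ on which $\Gamma$ has infinite image. The resulting sheaf satisfies the hypotheses of Proposition \ref{adic}, and its Frobenius is trivial on $\Sigma$. Hence $\#\Sigma\leq b(r(A),q)\chi$.
\end{proof}

\section{Shimura varieties}

\subsection{}Let $(G,X)$ be a Shimura datum of Hodge type, with a symplectic embedding $G\subset GSp(V)$. Let $d$ be the largest dimension of an irreducible constituent of $V_{\overline\Q}$ under $G$. Let $\mathscr S$ be an integral model of the Shimura variety at a place above $p$, with any level at $p$ and with sufficiently small level away from $p$. We only need that $\mathscr S$ carries the universal abelian scheme $A$, with $\ell$-adic monodromy in $G(\Q_\ell)$. This holds for the parahoric models of \cite{KP}, and for their normalizations in covers of deeper level at $p$.

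\begin{cor}\label{shimura}
Let $\overline U\to\mathscr S_{\overline\F_p}$ be a map from a smooth connected curve, whose $\ell$-adic monodromy is infinite. Then every model over $\F_q$ of the tower of level $\ell^i$ covers of this curve has limit at most $2b(d,q)$. For $q=p$ the limit is at most $d-1$.
\end{cor}

\begin{proof}
Since $\Gamma\subset G(\Q_\ell)$ we have $r(A)\leq d$, and Theorem \ref{tower} applies.
\end{proof}

\subsection{}For the rest of the paper let $p>2$ and $n=2m+1\geq3$. We use the unitary Shimura varieties described in \cite[\S\S5--6]{Ha}. Let $E$ be an imaginary quadratic field in which $p=\mathfrak p\overline{\mathfrak p}$ splits. Take a central division algebra of degree $n$ over $E$, split above $p$, with an involution of the second kind whose unitary group has signature $(2,n-2)$. Here $d=n$.

Let $\mathscr S$ be the moduli scheme over $\Z_p$ with Iwahori level structure of \cite{RZ}. It is projective. By Morita equivalence, the $\mathfrak p$-part of the universal chain of abelian schemes gives a periodic chain of $p$-divisible groups of height $n$, linked by isogenies of degree $p$. We name the two primes so that these groups have dimension $n-2$.

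At a geometric point of the special fiber, the contravariant Dieudonn\'e modules form a chain
$$\dots\supset M_i\supset M_{i+1}\supset\cdots,\qquad M_{i+n}=pM_i.$$
Let $N_i\subset M_i$ be the preimage of the Hodge filtration, which has colength $2$. The minimal Kottwitz--Rapoport stratum $\Sigma$ is defined by $N_i=M_{i+2}$ for all $i$. It is non-empty, by \cite[\S13]{Ha} or \cite[\S8]{Zh}.

Let $Z\subset\mathscr S_{\F_p}$ be defined by $N_i=M_{i+2}$ for all $i\not\equiv0\bmod n$. On $Z$, the only condition on $N_0$ is $M_1\supset N_0\supset M_3$. So in the local model, $Z$ corresponds to the projective line of $M_1/M_3$, and $\Sigma$ to one point of this line. By the local model diagram, $Z$ is a smooth projective curve and $\Sigma$ is a reduced divisor on it. Let $\overline C$ be a connected component of $Z_{\kbar}$ which meets $\Sigma$, and let $N>0$ be the number of points of $\Sigma$ on $\overline C$.

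\begin{lemma}\label{genus}
We have $2g(\overline C)-2=N\big(\frac1{p^m-1}+\frac1{p^{m+1}-1}\big)$.
\end{lemma}

\begin{proof}
We evaluate the Dieudonn\'e crystals on local lifts of $\overline C$, and keep the notation $M_i$, $N_i$. We obtain line bundles
$$L_i=M_i/M_{i+1},\qquad P=N_0/M_3,\qquad Q=M_1/N_0$$
on $\overline C$, with $L_{i+n}\cong L_i$. Verschiebung identifies $M_i$ with $F^*N_i$. Therefore $L_0\cong F^*P$ and $L_{-1}\cong F^*Q$, while $L_i\cong F^*L_{i+2}$ for $i\not\equiv0,-1$. Following the odd indices from $1$ to $n$, and the even ones from $2$ to $n-1$, we get
$$\deg L_1=p^{m+1}\deg P,\qquad\deg L_2=p^m\deg Q.$$
The divisor $\Sigma$ is the zero scheme of $P\to L_1$, and also of $L_2\to Q$. Hence
$$N=(p^{m+1}-1)\deg P=-(p^m-1)\deg Q.$$
By Grothendieck--Messing theory, the tangent bundle of $\overline C$ is $\mathrm{Hom}(P,Q)$. So $2g(\overline C)-2=\deg P-\deg Q$.
\end{proof}

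\begin{lemma}\label{infinite}
The $\ell$-adic monodromy of $A$ on $\overline C$ is infinite.
\end{lemma}

\begin{proof}
Write $\mathsf V$ for Verschiebung, so that $\mathsf VM_i=N_i$ at a $\kbar$-point. At a point of $\Sigma$ we have $\mathsf V^nM_i=p^2M_i$. So the slopes of $A$ there are $2/n$ and $1-2/n$.

At any other point of $\overline C$ we have $\mathsf VM_0\subset M_1$ and $\mathsf VM_0\not\subset M_2$. We also have $\mathsf V^mM_1=pM_0$ and $\mathsf V^mM_2=pM_1$. So $p^{-1}\mathsf V^{m+1}$ preserves $M_0$ and $M_1$, and is bijective on $M_0/M_1$. Hence $1/(m+1)$ is a slope of $A$ there, and the Newton polygon is not constant.

If the monodromy were finite, then $T_\ell A$ would become geometrically constant on a finite cover. Its Frobenius eigenvalues would then give the same Newton polygon at all closed points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\mathfrak a=\mathfrak p^{n-2}\overline{\mathfrak p}^2$. The rule $A\mapsto A/A[\mathfrak a]$, with the level structure transported by the quotient map, defines an automorphism $\delta$ of the prime-to-$p$ tower of $\mathscr S_{\F_p}$. It is the action of a central element of $G(\Q_p)$. It has finite order at each level, and it preserves $Z$ and $\Sigma$.

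At a point of $\Sigma$, the relation $\mathsf V^nM_i=p^2M_i$ shows that the $\mathfrak p$-part of the kernel of the Frobenius isogeny $A\to A^{(q)}$ is $A[\mathfrak p^{n-2}]$. This holds for each member of the chain, so by duality the whole kernel is $A[\mathfrak a]$. Thus the $q$-Frobenius agrees with $\delta$ on the points of $\Sigma$, at every level.

Twisting by $\delta^{-1}$ therefore gives a form of the tower of $Z$ over $\F_q$ in which all points above $\Sigma$ are rational. Choose a compatible system of connected components above $\overline C$ at the levels $\ell^i$. These are the curves $\overline C_i$. Each contains a rational point, so it descends to $\F_q$, and we obtain a model $(C_i)$.

This tower is \'etale, and it is infinite by Lemma \ref{infinite}. The $N$ points of $\Sigma$ on $\overline C$ split completely in it. Its limit is thus at least $N/(g(\overline C)-1)$, and Lemma \ref{genus} gives the result.
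\end{proof}

\begin{thebibliography}{BBGS}
\bibitem[Ab]{Ab} T. Abe, \emph{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. 31 (2018).
\bibitem[Ar]{Ar} M. Artin, \emph{Supersingular K3 surfaces}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).
\bibitem[BST]{BST} B. Bakker, A. Shankar, J. Tsimerman, \emph{Finiteness of function field-valued points on exceptional Shimura varieties}, preprint.
\bibitem[BBGS]{BBGS} A. Bassa, P. Beelen, A. Garcia, H. Stichtenoth, \emph{Towers of function fields over non-prime finite fields}, Mosc. Math. J. 15 (2015).
\bibitem[CE]{CE} R. Coleman, B. Edixhoven, \emph{On the semi-simplicity of the $U_p$-operator on modular forms}, Math. Ann. 310 (1998).
\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[DV]{DV} V. Drinfeld, S. Vl\u adu\c t, \emph{The number of points of an algebraic curve}, Funct. Anal. Appl. 17 (1983).
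\bibitem[ES]{ES} H. Esnault, A. Shiho, \emph{Convergent isocrystals on simply connected varieties}, Ann. Inst. Fourier 68 (2018).
\bibitem[GLX]{GLX} I. Gleason, D. G. Lim, Y. Xu, \emph{The connected components of affine Deligne--Lusztig varieties}, arXiv:2208.07195.
\bibitem[Ha]{Ha} T. Haines, \emph{Introduction to Shimura varieties with bad reduction of parahoric type}, Clay Math. Proc. 4 (2005).
\bibitem[vH]{vH} P. van Hoften, \emph{Mod $p$ points on Shimura varieties of parahoric level}, with an appendix by R. Zhou, Forum Math. Pi 12 (2024).
\bibitem[Ih]{Ih} Y. Ihara, \emph{Some remarks on the number of rational points of algebraic curves over finite fields}, J. Fac. Sci. Univ. Tokyo 28 (1981).
\bibitem[Ka]{Ka} K. Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.
\bibitem[KT]{KT} K. Kato, F. Trihan, \emph{On the conjectures of Birch and Swinnerton-Dyer in characteristic $p>0$}, Invent. Math. 153 (2003).
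\bibitem[Kz]{Kz} N. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).
\bibitem[Ke1]{Ke1} K. Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals I}, Compos. Math. 143 (2007).
\bibitem[Ke2]{Ke2} K. Kedlaya, \emph{\'Etale and crystalline companions I}, \'Epijournal G\'eom. Alg\'ebrique 6 (2022).
\bibitem[Ke3]{Ke3} K. Kedlaya, \emph{\'Etale and crystalline companions II}, preprint.
\bibitem[Ki]{Ki} M. Kisin, \emph{Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. 30 (2017).
\bibitem[KP]{KP} M. Kisin, G. Pappas, \emph{Integral models of Shimura varieties with parahoric level structure}, Publ. Math. IH\'ES 128 (2018).
\bibitem[Ko]{Ko} T. Koshikawa, \emph{Overconvergent unit-root $F$-isocrystals and isotriviality}, Math. Res. Lett. 24 (2017).
\bibitem[La]{La} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
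\bibitem[LR]{LR} R. Langlands, M. Rapoport, \emph{Shimuravariet\"aten und Gerben}, J. Reine Angew. Math. 378 (1987).
\bibitem[Lt]{Lt} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).
\bibitem[RZ]{RZ} M. Rapoport, Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.
\bibitem[Se]{Se} J.-P. Serre, \emph{Rational points on curves over finite fields}, Documents Math\'ematiques 18, Soc. Math. France, 2020.
\bibitem[SB]{SB} N. Shepherd-Barron, \emph{Semi-stability and reduction mod $p$}, Topology 37 (1998).
\bibitem[Su]{Su} X. Sun, \emph{Remarks on semistability of $G$-bundles in positive characteristic}, Compos. Math. 119 (1999).
\bibitem[TVZ]{TVZ} M. Tsfasman, S. Vl\u adu\c t, Th. Zink, \emph{Modular curves, Shimura curves, and Goppa codes, better than Varshamov--Gilbert bound}, Math. Nachr. 109 (1982).
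\bibitem[Zh]{Zh} R. Zhou, \emph{Mod $p$ isogeny classes on Shimura varieties with parahoric level structure}, Duke Math. J. 169 (2020).
\bibitem[Zi]{Zi} Th. Zink, \emph{Degeneration of Shimura surfaces and a problem in coding theory}, Lecture Notes in Comput. Sci. 199, Springer, 1985.
\end{thebibliography}
\end{document}
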